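# Semistable Reduction with a Base Change Independent of the Dimension

Claude

*Autonomous unpublished manuscript*

## §1. Introduction

In this paper we show that the degree of the base change needed for semistable reduction is bounded in terms of the multiplicities of the special fibre alone, in all dimensions at once. We then use this to realize every projective toric variety as the base of a fibration on a smooth Calabi–Yau manifold. We work over $\mathbb C$.

Let $f:P\to C$ be a morphism from a smooth variety to a smooth curve, smooth outside a point $0\in C$. Suppose that $f^*(0)=\sum h_iF_i$ has simple normal crossing (snc) support. By the theorem of Kempf, Knudsen, Mumford and Saint-Donat [10], after some base change $t=w^N$ the family has a smooth model whose special fibre is reduced and snc. For families of curves one may take $N=\operatorname{lcm}(h_i)$. In higher dimension the proof needs a further factor, which comes from dilating lattice polytopes.

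**Problem I.** *Can $N$ be chosen to depend only on the set of multiplicities $\{h_i\}$, and not on the dimension or on the number of components?*

A base change is a cyclic cover, so this is a case of the following.

**Problem II** (cyclic covers). *Let $H$ be a finite set of positive integers. Is there an $N$ such that every $N$-fold cyclic cover, branched along an snc divisor with multiplicities in $H$, has a semistable resolution?*

The proof in [10] gives no explicit factor. The first effective bound is due to Haase, Paffenholz, Piechnik and Santos [9]. It is doubly exponential in the dimension and the volume of the polytope. Liu [14] showed that all sufficiently large dilations of a given polytope have unimodular triangulations, with a threshold depending on the polytope. These results give no bound when the dimension grows.

We answer both problems affirmatively.

**Definition.** Let $P$ be a smooth variety and $\mathcal L$ a line bundle. Let $s$ be a section of $\mathcal L^{N}$ whose divisor $F=\sum_{i=1}^n h_iF_i$ has snc support, and put $Y=\{w^N=s\}\subset\mathcal L$. A *semistable resolution* of $Y$ is a projective morphism $W\to Y$ such that:

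1. $W$ is smooth (possibly disconnected), and $W\to Y$ is an isomorphism over $P\setminus F$;
2. $E=\operatorname{div}(w)$ is a reduced snc divisor on $W$.

It is *log crepant* if $K_W+E=\pi^*(K_P+F_{\rm red})$, where $\pi:W\to P$ is the induced map.

**Theorem 1.1** (Main Theorem). *For each finite set $H$ of positive integers there is a positive integer $\nu(H)$ with the following property. Let $Y\to P$ be as above, of any dimension, with all $h_i\in H$. Then $Y$ has a log crepant semistable resolution in each of these cases:*

1. *$N$ is a multiple of $\nu(H)$;*
2. *$N$ is a multiple of $\operatorname{lcm}(H)$, and the components through any one point of $P$ have at most three different multiplicities.*

*In particular, Problem I has an affirmative answer.*

In (2) any number of components may meet. The number three is sharp (Example 4.2).

Our application concerns the bases of fibrations.

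**Definition.** A *Calabi–Yau manifold* is a simply connected smooth projective variety $X$ with $K_X\sim0$ and $H^i(X,\mathcal O_X)=0$ for $0<i<\dim X$. A *weak Fano manifold* is a smooth projective variety with $-K$ nef and big. A *fibration* is a surjective morphism with connected fibres onto a normal variety of smaller dimension.

The base of a fibration on a Calabi–Yau manifold is rationally connected [12] and carries a klt Calabi–Yau boundary [1]. The base of a fibration on a weak Fano manifold is log Fano [16], but need not be weak Fano [7]. It is natural to ask which such varieties occur. The difficulty is that the total space has to be smooth.

**Definition.** Let $B$ be a smooth projective variety and $D=\sum D_i$ a reduced snc divisor. The pair $(B,D)$ is *asymptotically weak log Fano* if $-(K_B+D)$ is nef and $-(K_B+\sum(1-\beta_i)D_i)$ is nef and big for some rational numbers $0<\beta_i\le1$.

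With "ample" in place of "nef and big", this is the notion of Cheltsov and Rubinstein [5].

**Theorem 1.2.** *If $(B,D)$ is asymptotically weak log Fano, there are fibrations $W\to B$ and $X\to B$ with $W$ a weak Fano manifold and $X$ a Calabi–Yau manifold.*

**Corollary 1.3.** *Every projective toric variety and every Schubert variety is the base of a fibration on a Calabi–Yau manifold, and of a fibration on a weak Fano manifold.*

For comparison, the toric base surfaces of elliptic Calabi–Yau threefolds form a finite list [15]. Also, "weak Fano" cannot be replaced by "Fano": by [4], a surface which is the image of a Fano manifold has Picard number at most $9$. We do not decide whether *every* log Fano variety occurs as a base.

The combinatorial tools that we use are known. They are the dilation theorem of [10] and the lifting of triangulations due to Dais, Haase and Ziegler [6]. The new point is that repeated multiplicities can be merged before one dilates. This lets us choose the degree of a cover first and the dimension of its base afterwards, which is what Theorem 1.2 requires. For other constructions of Calabi–Yau manifolds from cyclic covers and from unimodular triangulations, see [17] and [18].

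Section 2 collects the facts on triangulations that we quote. In Section 3 we triangulate the simplex attached to the multiplicities. Theorem 1.1 is proved in Section 4, and Theorem 1.2 and Corollary 1.3 in Section 5.

## §2. Some properties of lattice triangulations

**Definition.** A lattice simplex in $\mathbb R^n$ is *unimodular* if its edge vectors at one vertex form a basis of the intersection of $\mathbb Z^n$ with their real span. A subdivision of a lattice polytope into lattice polytopes is *regular* if its maximal cells are the domains of linearity of a convex piecewise linear function. A lattice triangulation is *full* if every lattice point of the polytope is a vertex.

Faces of unimodular simplices are unimodular. A regular triangulation restricts to a regular triangulation of each face of the polytope.

**Proposition 2.1** ([9, §1.1, §2.1]). *Every regular lattice subdivision can be refined to a full regular triangulation. In a full triangulation, every simplex of dimension at most $2$ is unimodular.*

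**Theorem 2.2** (Knudsen–Mumford–Waterman; [10, Ch. III], [9, §4]). *For each lattice polytope $Q$ there is a positive integer $c$ such that $kcQ$ has a regular unimodular triangulation for every integer $k\ge1$.*

## §3. The simplex $\Sigma(h,N)$

Let $h=(h_1,\dots,h_n)$ be a sequence of positive integers, each dividing $N$. Put
$$
\Sigma(h,N)=\Big\{a\in\mathbb R_{\ge0}^n\ \Big|\ \sum h_ia_i=N\Big\}.
$$
This is the lattice simplex with vertices $(N/h_i)e_i$. For $I\subset\{1,\dots,n\}$ let $\Sigma_I$ be the face spanned by the vertices with $i\in I$.

The next lemma is a local form of the lifting argument of [6]; see also [9, §2].

**Lemma 3.1.** *Let $h'=(h_1,\dots,h_n,h_n)$, and define*
$$
p:\Sigma(h',N)\to\Sigma(h,N),\qquad p(a)=(a_1,\dots,a_{n-1},a_n+a_{n+1}).
$$
*Let $\mathcal T$ be a regular triangulation of $\Sigma(h,N)$. Then there is a regular triangulation $\mathcal T'$ of $\Sigma(h',N)$ such that, for every $\tau\in\mathcal T$, the set $p^{-1}(\tau)$ is a union of simplices of $\mathcal T'$. If $\tau$ is unimodular, so are all these simplices.*

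**Proof.** Setting $z=a_{n+1}$ gives a lattice-preserving identification
$$
\Sigma(h',N)=\{(b,z)\mid b\in\Sigma(h,N),\ 0\le z\le b_n\}.
$$
So $p^{-1}(\tau)$ is the convex hull of the lattice points $(v,0)$ and $(v,v_n)$, where $v$ runs over the vertices of $\tau$. These polytopes and their faces form a lattice subdivision. It is regular, because we may compose with $p$ a convex function defining $\mathcal T$. Let $\mathcal T'$ be a full regular refinement (Proposition 2.1).

Let $\tau$ be unimodular of dimension $d$. If $b_n$ vanishes on $\tau$, then $p^{-1}(\tau)$ is a copy of $\tau$ and there is nothing to prove.

Otherwise $p^{-1}(\tau)$ has dimension $d+1$. Let $\sigma\in\mathcal T'$ be a $(d+1)$-simplex in it. Its $d+2$ vertices map to lattice points of $\tau$, hence to vertices of $\tau$. Every vertex of $\tau$ occurs, since $\dim p(\sigma)\ge d$. Thus exactly two vertices of $\sigma$ have the same image.

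As $\mathcal T'$ is full, the edge joining these two vertices contains no other lattice point. Its vector is therefore $\pm(0,1)$, which generates the kernel of the projection of lattices. The other $d$ edges at one end of this edge project to the edges of $\tau$ at a vertex, and those form a lattice basis. Hence $\sigma$ is unimodular. ∎

Now fix $H$. We also write $H$ for the sequence listing each of its elements once. Put $\ell=\operatorname{lcm}(H)$. Apply Theorem 2.2 to the single simplex $Q=\Sigma(H,\ell)$, which has dimension $|H|-1$, and define
$$
\nu(H)=c\,\ell .
$$
The bound of [9] makes this number effective.

**Proposition 3.2.** *Let $h$ be a sequence of any length with entries in $H$.*

1. *If $\nu(H)\mid N$, then $\Sigma(h,N)$ has a regular unimodular triangulation.*
2. *If $\ell\mid N$, then $\Sigma(h,N)$ has a regular triangulation which is unimodular on every face $\Sigma_I$ with $|\{h_i\mid i\in I\}|\le3$.*

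**Proof.** Let $\bar h$ list the distinct entries of $h$. Then $\Sigma(\bar h,N)$ is a face of $\Sigma(H,N)=(N/\ell)Q$. In case (1), give it a regular unimodular triangulation. In case (2), give it a full regular triangulation, which is unimodular on its faces of dimension at most $2$.

Up to order, $h$ arises from $\bar h$ by repeating one entry at a time. Apply Lemma 3.1 at each step. The composite projection $p:\Sigma(h,N)\to\Sigma(\bar h,N)$ adds up the coordinates of equal weight. We obtain a regular triangulation of $\Sigma(h,N)$ in which the inverse image of each unimodular simplex is a union of unimodular simplices. This proves (1).

In case (2), the projection $p$ maps $\Sigma_I$ into a face of dimension at most $2$, so the same conclusion holds on $\Sigma_I$. ∎

## §4. Crepant resolution of cyclic covers

Let $P$, $\mathcal L$, $s$, $F$ and $Y$ be as in §1. Let $\mathcal K$ be the set of those $I\subset\{1,\dots,n\}$ for which $\bigcap_{i\in I}F_i\ne\emptyset$.

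**Proposition 4.1.** *Assume that each $h_i$ divides $N$. Assume also that $\Sigma(h,N)$ has a regular triangulation which is unimodular on $\Sigma_I$ for all $I\in\mathcal K$. Then $Y$ has a log crepant semistable resolution.*

**Sketch of the proof.** This is the toroidal method of [10]. The triangulation gives a toric resolution $\mathcal W\to U$ of the model cover $w^N=x_0\prod x_i^{h_i}$. Local equations of the $F_i$ map open sets $V\subset P$ to $U$, and we form
$$
\begin{array}{ccc}
W_V&\longrightarrow&\mathcal W\\
\downarrow&&\downarrow\\
V&\longrightarrow&U .
\end{array}
$$
The fibre products $W_V$ glue because $\mathcal W\to U$ is equivariant.

We now give the details. Add a coordinate with index $0$, and put
$$
h(a)=a_0+\sum_{i=1}^nh_ia_i,\qquad
\Lambda=\{a\in\mathbb Z^{n+1}\mid h(a)\equiv0 \bmod N\}.
$$
Let $T$ be the torus with cocharacter lattice $\Lambda$. Its character group is freely generated by $x_1,\dots,x_n$ and the character $w$ given by $h/N$, and
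$$
w^N=x_0\prod x_i^{h_i}.
$$

For $I\in\mathcal K$ let $\sigma_I$ be the cone spanned by the $e_i$ with $i\in I$. These cones, with the lattice $\mathbb Z^{n+1}$, define a toric open subset $U\subset\mathbb C^*\times\mathbb C^n$.

Regard $\Sigma(h,N)$ as lying in $\{a_0=0\}$. The cones over the simplices of the triangulation subdivide the $\sigma_I$. Let $\mathcal W$ be the toric variety of this subdivision with the lattice $\Lambda$, and let $\rho:\mathcal W\to U$ be the natural map.

**Claim I.** *$\mathcal W$ is smooth, and $\operatorname{div}(w)$ is its reduced toric boundary. The map $\rho$ is proper and has a $T$-invariant relatively ample divisor. The sheaf of logarithmic $1$-forms on $\mathcal W$ is the pull-back of that on $U$.*

**Proof.** Let $v_0,\dots,v_d$ be the vertices of a simplex in some $\Sigma_I$ with $I\in\mathcal K$, and let $a\in\Lambda$ lie in their linear span. Then $a-(h(a)/N)v_0$ is an integral vector in the span of the $v_j-v_0$. By unimodularity it is an integral combination of these vectors. So $v_0,\dots,v_d$ are part of a basis of $\Lambda$, and $\mathcal W$ is smooth.

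Since $h(v_j)/N=1$, the function $w$ has order one along each toric divisor.

The two fans have the same support, so $\rho$ is proper. A convex function defining the triangulation may be taken rational, and a multiple of its homogeneous extension gives the relatively ample divisor.

Both sheaves of logarithmic forms are free on $dx_0/x_0,\dots,dx_n/x_n$. ∎

Cover $P$ by Zariski open sets $V$ on which $\mathcal L$ has a generator $e$ and each $F_i$ has an equation $x_i$. Then $s=x_0\prod x_i^{h_i}\,e^N$ for a unit $x_0$. This defines a morphism $x=(x_0,\dots,x_n):V\to U$. Put $W_V=V\times_U\mathcal W$.

**Claim II.** *$W_V$ is a log crepant semistable resolution of $Y|_V$.*

**Proof.** The function $w$ defines a morphism $W_V\to Y|_V$. It is an isomorphism over $V\setminus F$, because over the open torus $\rho$ is the cover $w^N=x_0\prod x_i^{h_i}$.

We check that the map
$$
T\times V\to U,\qquad (t,v)\mapsto t\cdot x(v)
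$$
is smooth. Suppose that exactly the $x_i$ with $i\in I$ vanish at $v$. Their differentials are independent at $v$, by the snc condition. The $T$-orbit supplies all the remaining coordinate directions. So the differential is surjective.

Now $(t,v,z)\mapsto(t,v,tz)$ is an isomorphism
$$
T\times W_V\ \cong\ (T\times V)\times_U\mathcal W .
$$
Thus $T\times W_V\to T\times V$ is a smooth base change of $\rho$, and the boundary of $U$ pulls back to $T\times F_{\rm red}|_V$. By Claim I, $W_V$ is smooth and projective over $V$, the divisor of $w$ is reduced and snc, and the log crepant formula holds. ∎

**Claim III.** *The $W_V$ glue to a log crepant semistable resolution $W$ of $Y$.*

**Proof.** On an overlap we have $x_i'=g_ix_i$ for $i\ge1$ and $e'=g^{-1}e$, with units $g_i$ and $g$. Hence $x_0'=g^N\prod g_i^{-h_i}\,x_0$. So $x'=\gamma\cdot x$, where
$$
\gamma=(g_1,\dots,g_n,g):V\cap V'\to T .
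$$
These maps form a cocycle, and their action on $\mathcal W$ glues the $W_V$.

The local sections $we$ of $\pi^*\mathcal L$ agree on overlaps, so we get a morphism $W\to Y$. The pull-backs of the $T$-invariant relatively ample divisor also agree, so this morphism is projective. The other conditions are local. ∎

This proves Proposition 4.1.

**Proof of Theorem 1.1.** Combine Propositions 3.2 and 4.1. For Problem I, shrink $C$ so that a local parameter $t$ vanishes only at $0$, and take $\mathcal L=\mathcal O_P$ and $s=f^*t$. Then $Y$ is the base change by $t=w^N$. ∎

**Example 4.2.** The cover
$$
w^{30}=x_1x_2^6x_3^{10}x_4^{15}
$$
of $\mathbb C^4$ has no semistable resolution, although $30$ is the least common multiple of its four multiplicities.

Suppose that $W$ is one. Each component $E_j$ of $E$ gives a vector $a^j=(\operatorname{ord}_{E_j}x_i)_i\in\mathbb Z_{\ge0}^4$ satisfying
$$
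a_1+6a_2+10a_3+15a_4=30 .
$$
The arc $x=(u,u^4,u^2,u)$, $w=u^2$ lifts to $W$. Its orders of contact $m_j$ with the $E_j$ satisfy $\sum m_j=2$ and $\sum m_ja^j=(1,4,2,1)$.

So $(1,4,2,1)$ is a sum of two solutions. One of them has $a_4=0$, and then $a_1=0$ by parity. But $3a_2+5a_3=15$ has no solution with $0\le a_2\le4$ and $0\le a_3\le2$.

## §5. Fibrations on Calabi–Yau manifolds

Let $(B,D)$ be asymptotically weak log Fano, and put $M=-(K_B+D)$. The pair $(B,\sum(1-\beta_i)D_i)$ is klt, and its log anticanonical divisor is nef and big. By the basepoint-free theorem [13, Theorem 3.3], every nef divisor on $B$ is therefore semiample.

Choose $N_0>0$ so that the numbers $b_i=N_0\beta_i$ are integers and both $N_0M$ and $N_0M+A$ are free, where $A=\sum b_iD_i$. The divisor $N_0M+A$ is big.

Put $H=\{1\}\cup\{b_i\}$, and fix a common multiple $N\ge4$ of $N_0$ and $\nu(H)$. Then
$$
L=NM+A
$$
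is free and big.

Only now do we choose the variety to be covered. Let
$$
q:P=\operatorname{Proj}_B\operatorname{Sym}\big(\mathcal O_B(L)\oplus\mathcal O_B^{\,N-1}\big)\to B,
$$
with tautological class $\xi$. The summands give fibre coordinates $u_0,\dots,u_{N-1}$, whose divisors $U_j$ satisfy
$$
U_0\sim\xi-q^*L,\qquad U_j\sim\xi\quad(j\ge1),\qquad K_P+\sum_{j=0}^{N-1} U_j\sim q^*K_B .
$$
The class $\xi$ is free. It is also big: $U_1\cap\dots\cap U_{N-1}$ is a section on which $\xi$ restricts to $L$, so $\xi^{\dim P}=L^{\dim B}>0$.

The divisor
$$
F=q^*A+\sum_{j=0}^{N-1}U_j\ \sim\ N(\xi-q^*M)
$$
has snc support and multiplicities in $H$. Let $\pi:W\to P$ be the resolution of the corresponding $N$-fold cover constructed in §4. Here $\dim P=\dim B+N-1$ grows with $N$, so we need $\nu(H)$ to be independent of the dimension.

**Lemma 5.1.** *$W$ is a weak Fano manifold with $-K_W\sim\pi^*\xi$, and $W\to B$ is a fibration.*

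**Proof.** Over the generic point of $B$ the cover is $w^N=\gamma\,u_0\cdots u_{N-1}$ with $\gamma\in\mathbb C(B)^*$, which is geometrically irreducible. So $W$ is connected, and $W\to B$ has connected fibres.

We have $E\sim\pi^*(\xi-q^*M)$ and $K_P+F_{\rm red}\sim-q^*M$. Hence
$$
K_W=\pi^*(K_P+F_{\rm red})-E\sim-\pi^*\xi .\qquad∎
$$

Take a general member of $|\xi|$,
$$
P_0=\{\varphi u_0+c_1u_1+\dots+c_{N-1}u_{N-1}=0\},\qquad 0\ne\varphi\in H^0(B,L),\quad c_j\in\mathbb C^*.
$$
Put $X=\pi^{-1}(P_0)$, and let $g:X\to B$ be the projection.

**Theorem 5.2.** *$X$ is a Calabi–Yau manifold of dimension $\dim B+N-2$, and $g$ is a fibration.*

**Proof.**

(1) *Canonical class and cohomology.* By Bertini's theorem $X$ is smooth, and by adjunction $K_X\sim0$. Kawamata–Viehweg vanishing gives $H^i(W,\mathcal O_W)=0$ for $i>0$. By Serre duality, $H^i(W,K_W)=0$ for $i<\dim W$. The sequence
$$
0\to\mathcal O_W(K_W)\to\mathcal O_W\to\mathcal O_X\to0
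$$
now shows that $X$ is connected and that $H^i(X,\mathcal O_X)=0$ for $0<i<\dim X$.

(2) *The general fibre.* For general $b\in B$, the smooth fibre $X_b$ is birational to the cover $w^N=\prod u_j$ of a hyperplane $\sum_{j=0}^{N-1}c_ju_j=0$ with all $c_j\ne0$.

Substitute $u_j=z_j^N$ and $w=\prod z_j$. This shows that the cover is birational to $\Phi/G$, where
$$
\Phi=\Big\{\sum c_jz_j^N=0\Big\}\subset\mathbb P^{N-1},\qquad
G=\Big\{\zeta\in\mu_N^N\ \Big|\ \prod\zeta_j=1\Big\}\Big/\mu_N .
$$
This is the Greene–Plesser quotient [8]. In particular $X_b$ is irreducible, so $g$ is a fibration.

Since $N\ge4$, the hypersurface $\Phi$ is simply connected. The group $G$ is generated by the elements having entries $\zeta,\zeta^{-1}$ in two places $i,j$ and $1$ elsewhere. Such an element fixes the nonempty set $\Phi\cap\{z_i=z_j=0\}$.

By Armstrong's theorem [2], $\pi_1(\Phi/G)$ is the quotient of $G$ by the subgroup generated by the elements with fixed points. It is therefore trivial. Resolving quotient singularities does not change the fundamental group [11, Theorem 7.8], and the fundamental group is a birational invariant of smooth projective varieties. So $\pi_1(X_b)=1$.

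(3) *A rational section.* The generic fibre of $P_0\to B$ is a projective space of dimension $N-2\ge2$ over $\mathbb C(B)$, on which the $U_j$ cut out distinct hyperplanes. Choose a $\mathbb C(B)$-point lying on $U_1$ and on no other $U_j$.

Only one component of $F$ passes through this point, and a ray is not subdivided. So near this point $X$ is the cover $w^N=(\text{unit})\cdot u_1$ of $P_0$, and the point lifts to $X$ with $w=0$.

We obtain a rational section $\sigma$ of $g$. It is a morphism on an open set $B'\subset B$ whose complement has codimension at least $2$.

(4) *The fundamental group.* Weak Fano manifolds are simply connected [19], and the fibration $W\to B$ is surjective on fundamental groups. Hence $\pi_1(B')=\pi_1(B)=1$.

Choose a dense Zariski open set $B^\circ\subset B'$ over which $g$ is smooth, and put $X^\circ=g^{-1}(B^\circ)$. By (2), $X^\circ\to B^\circ$ is a fibre bundle with connected, simply connected fibres. So $\sigma$ induces an isomorphism $\pi_1(B^\circ)\cong\pi_1(X^\circ)$.

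Since $X$ is smooth, $\pi_1(X^\circ)\to\pi_1(X)$ is surjective. Thus $\sigma_*:\pi_1(B^\circ)\to\pi_1(X)$ is surjective. It factors through $\pi_1(B')=1$, so $\pi_1(X)=1$. ∎

Lemma 5.1 and Theorem 5.2 together give Theorem 1.2.

**Proof of Corollary 1.3.** These varieties are normal, so their resolutions have connected fibres. It is therefore enough to find a projective resolution $B$ with a reduced snc divisor $D$ such that $-(K_B+D)$ is nef and some $\sum b_iD_i$ with all $b_i>0$ is ample.

For a toric variety, take a projective toric resolution and its toric boundary. Then $K_B+D\sim0$. An ample divisor whose polytope contains the origin in its interior has all $b_i>0$.

For a Schubert variety, take a Bott–Samelson resolution and its standard boundary. Then $-(K_B+D)$ is the pull-back of an ample class on the full flag variety [3, §2.2], so it is nef. The resolution is a tower of $\mathbb P^1$-bundles with sections, and $D$ consists of the pull-backs of these sections. At each stage, the new section plus a large multiple of the previous ample divisor is ample. This gives the $b_i$. ∎

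**Remark 5.3.** Let $B$ be a smooth projective toric surface, and let $A=\sum b_iD_i$ be ample with all $b_i>0$. At most three different multiplicities of $F$ meet at any point of $P$. By Theorem 1.1(2), any common multiple $N\ge4$ of the $b_i$ can then be used.

For example, the Hirzebruch surface $\mathbb F_e$ has rays $(1,0),(0,1),(-1,e),(0,-1)$, and $(b_i)=(1,1,e,1)$ gives an ample divisor. So for every $e\ge4$, the surface $\mathbb F_e$ is the base of a fibration on a Calabi–Yau manifold of dimension $e$.

## References

[1] F. Ambro, *The moduli b-divisor of an lc-trivial fibration*, Compos. Math. 141 (2005).

[2] M. A. Armstrong, *The fundamental group of the orbit space of a discontinuous group*, Proc. Cambridge Philos. Soc. 64 (1968).

[3] M. Brion and S. Kumar, *Frobenius Splitting Methods in Geometry and Representation Theory*, Birkhäuser, 2005.

[4] C. Casagrande, *On the Picard number of divisors in Fano manifolds*, Ann. Sci. Éc. Norm. Supér. 45 (2012).

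[5] I. Cheltsov and Y. Rubinstein, *Asymptotically log Fano varieties*, Adv. Math. 285 (2015).

[6] D. Dais, C. Haase and G. M. Ziegler, *All toric local complete intersection singularities admit projective crepant resolutions*, Tohoku Math. J. 53 (2001).

[7] O. Fujino and Y. Gongyo, *On images of weak Fano manifolds*, Math. Z. 270 (2012).

[8] B. Greene and M. R. Plesser, *Duality in Calabi–Yau moduli space*, Nuclear Phys. B 338 (1990).

[9] C. Haase, A. Paffenholz, L. Piechnik and F. Santos, *Existence of unimodular triangulations – positive results*, Mem. Amer. Math. Soc. 270 (2021); arXiv:1405.1687.

[10] G. Kempf, F. Knudsen, D. Mumford and B. Saint-Donat, *Toroidal Embeddings I*, Lecture Notes in Math. 339, Springer, 1973.

[11] J. Kollár, *Shafarevich maps and plurigenera of algebraic varieties*, Invent. Math. 113 (1993).

[12] J. Kollár and M. Larsen, *Quotients of Calabi–Yau varieties*, in Algebra, Arithmetic, and Geometry II, Birkhäuser, 2009.

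[13] J. Kollár and S. Mori, *Birational Geometry of Algebraic Varieties*, Cambridge Univ. Press, 1998.

[14] G. Liu, *Unimodular triangulations of sufficiently large dilations*, arXiv:2112.04654.

[15] D. Morrison and W. Taylor, *Toric bases for 6D F-theory models*, Fortschr. Phys. 60 (2012).

[16] Yu. Prokhorov and V. Shokurov, *Towards the second main theorem on complements*, J. Algebraic Geom. 18 (2009).

[17] M. Sheng, J. Xu and K. Zuo, *Maximal families of Calabi–Yau manifolds with minimal length Yukawa coupling*, Commun. Math. Stat. 1 (2013).

[18] J. Singh, *Smooth Calabi–Yau varieties with large index and Betti numbers*, arXiv:2502.07031.

[19] S. Takayama, *Simple connectedness of weak Fano varieties*, J. Algebraic Geom. 9 (2000).
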